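\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{lem}[thm]{\bf Lemma}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{ex}[thm]{\bf Example}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ms}{\mathscr}
\newcommand{\pf}{\noindent{\bfseries Proof. }}
\newcommand{\U}{\mc U}
\newcommand{\V}{\mc V}
\newcommand{\W}{\mc W}
\newcommand{\F}{\mc F}
\newcommand{\M}{\mc M}
\newcommand{\cH}{\mc H}
\newcommand{\cZ}{\mc Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\bV}{\mathbb V}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sN}{\mathsf N}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\bfm}{{\bf m}}
\newcommand{\bfd}{{\bf d}}
\newcommand{\bfi}{{\bf i}}
\newcommand{\e}{\epsilon}
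\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ot}{\otimes}
\newcommand{\td}{\widetilde}
\newcommand{\cyc}{{\rm cyc}}

\begin{document}
\title[Spectrum of transfer matrices]{Spectrum of transfer matrices for generalized quantum group of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the joint spectrum of the transfer matrices of the generalized quantum group $\U(\e)$ of type $A$ on every module obtained from an irreducible module of the affine Hecke algebra by Schur--Weyl duality. The sequence $\e$, the weight and the twist are arbitrary. The eigenvalues are points on Mirkovi\'c--Vilonen cycles, and their multiplicities are governed by the transition matrix between the dual canonical basis and the Mirkovi\'c--Vilonen basis. For a real module, only one cycle occurs. As an application, we prove that in type $A$ the dual canonical basis expands positively in the Mirkovi\'c--Vilonen basis, and that every cluster monomial belongs to the latter basis.
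\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The generalized quantum group $\U(\e)$ of type $A$ is a Hopf algebra which depends on a sequence $\e$ of $M$ zeros and $N$ ones, and is closely related to the quantum affine superalgebra of $\mf{gl}_{M|N}$. It was found in \cite{KOS} as the symmetry of certain $R$ matrices coming from solvable lattice models in three dimensions.

For arbitrary $\e$, Kwon and Yu \cite{KY} showed that this symmetry determines the $R$ matrix on two modules of fundamental type, and that its spectral decomposition is independent of $\e$. Kwon and Lee \cite{KL} then constructed an exact Schur--Weyl functor $\F_\e$ with values in $\U(\e)$-modules, whose source may be taken to be the modules over the affine Hecke algebras. For $M\neq N$ they proved that it sends an irreducible module $L$ to an irreducible module or to zero. The Kirillov--Reshetikhin modules of \cite{KY} are among the modules $\F_\e(L)$.

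The $R$ matrix is the local ingredient of a lattice model. To solve the model, one has to diagonalize the commuting transfer matrices built from it. On tensor products of natural representations this is done by the Bethe ansatz. Its completeness is proved in \cite{MTV} for the Yangian of $\mf{gl}_n$ and in \cite{CLV} for that of $\mf{gl}_{M|N}$; see \cite{RTV} for the trigonometric case and \cite{MR} for tame modules. When the spectral parameters are in resonance, however, such a tensor product has many composition factors, and every non-zero $\F_\e(L)$ occurs in this way. One then has to decide which eigenvalues belong to which factor. As far as we know, this has been open for general $L$, even when $\e$ is homogeneous.

The purpose of this paper is to solve this problem for all $\e$ and $L$. The answer is given by the Mirkovi\'c--Vilonen cycles (simply MV cycles). Let $\sN$ be the group of upper unitriangular matrices of a sufficiently large size. The classes $[L]$ form the dual canonical basis of $\C[\sN]$, while the MV cycles $Z$ give another basis $\{b_Z\}$ \cite{BKK}. We write
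\begin{equation}\label{eq:a}
[L]=\sum_Z a_Z(L)\,b_Z .
\end{equation}

We first show that a joint eigenvalue $\tau=(\tau_s(u))_{s\geq 0}$ of the transfer matrices defines a point $p(\tau)$ on an MV cycle, by taking the polar factor of the matrix $(\tau_{j-i}(q^{2i}u))_{i\le j}$ at $u=1$. For every weight $\bfm$ and every twist, the generalized eigenspace in $\F_\e(L)$ satisfies
\begin{equation*}
\dim \F_\e(L)_{\bfm,\tau}=\sum_Z a_Z(L)\,\mu(\tau,Z),
\end{equation*}
where $\mu(\tau,Z)$ is an intersection multiplicity, independent of $L$, which is positive exactly when $p(\tau)\in Z$ (Theorem \ref{thm:spectrum}). The numbers $a_Z(L)$, which do not involve $\e$, turn out to be the multiplicities of a coherent sheaf along the cycles $Z$ (Theorem \ref{thm:cycle}).

Next, we prove that the sum \eqref{eq:a} has a single term, with coefficient one, whenever $L$ is real (Theorem \ref{thm:real}). Hence the spectrum on $\F_\e(L)$ is cut out by one MV cycle. On the weight spaces with all $m_a\le 1$, it is simple for a generic twist (Corollary \ref{cor:complete}).

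As an application, we obtain two results on bases in type $A$ (Corollary \ref{cor:MV}). The dual canonical basis expands in the MV basis with non-negative coefficients, and every cluster monomial in $\C[\sN]$ belongs to the MV basis. Evidence for the first statement, by way of characteristic cycles, is given in \cite{LL}. The second has been expected since the work of Anderson and Kogan \cite{AK}; see also \cite{BKK,BDK}. We know of no earlier proof of either statement for arbitrary rank.

Several ingredients of our approach come from earlier works. The fusion relation in Proposition \ref{prop:recursion} is well known in the theory of spin chains (cf.~\cite{AKLTZ,MN}). A relation between Bethe algebras, Cherednik algebras and classical many-body systems appears in \cite{MTV2,BLZZ}. The passage to zastava spaces is suggested by the description of double affine Hecke algebras in terms of Coulomb branches \cite{BEF}, although we do not use that description. Our main tools are the theorem of Oblomkov on the center \cite{Ob}, the product formula of Baumann, Kamnitzer and Knutson \cite{BKK}, and the theory of real modules in \cite{KKKO1,KKKO2}. The use of the invariant $\La$ together with Laurent expansions follows \cite{KK}; see also \cite{Sa}.

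The paper is organized as follows. Section \ref{sec:transfer} introduces the transfer matrices and their recursion. In Section \ref{sec:DAHA}, we realize them in the center of a double affine Hecke algebra. In Section \ref{sec:MV}, we identify the spectrum with MV cycles. Section \ref{sec:real} treats real modules and gives the applications.

\section{Transfer matrices for $\U(\e)$}\label{sec:transfer}

\subsection{$R$ matrix and fusion}
We work over $\C$ and fix $q\in\C^\times$ which is not a root of unity. Let $\e=(\e_1,\dots,\e_n)\in\{0,1\}^n$. Put $q_a=q$ if $\e_a=0$, and $q_a=-q^{-1}$ if $\e_a=1$. Only the $R$ matrices of $\U(\e)$ enter our proofs, so there is no restriction on $n$ or $\e$.

Let $\V=\bigoplus_{a=1}^n\C v_a$ be the natural representation. Define $\sigma\in{\rm End}(\V^{\ot2})$ by
\begin{equation*}
\sigma(v_a\ot v_b)=
\begin{cases}
q_a\,v_a\ot v_a, & \text{if $a=b$},\\
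v_b\ot v_a, & \text{if $a<b$},\\
v_b\ot v_a+(q-q^{-1})\,v_a\ot v_b, & \text{if $a>b$}.
\end{cases}
\end{equation*}
It satisfies the braid relation and $(\sigma-q)(\sigma+q^{-1})=0$; the map $q^{-1}\sigma^{-1}$ is the one in \cite[(3.1)]{KY}. Let $P$ be the flip, and put
\begin{equation*}
\check R(w)=\sigma+\frac{q-q^{-1}}{w-1},\qquad R(w)=P\check R(w).
\end{equation*}
Up to a scalar and the substitution $w\mapsto w^{-1}$, this is the $R$ matrix of \cite{KY} on two natural representations. We have $\check R(q^{-2})=\sigma-q$, $\check R(q^{2})=\sigma+q^{-1}$, and
\begin{equation}\label{eq:YB}
\check R_1(w)\check R_2(ww')\check R_1(w')=\check R_2(w')\check R_1(ww')\check R_2(w),
\end{equation}
where a subscript $k$ refers to the $k$-th and $(k+1)$-th factors.

For $s\ge 0$, let $\W_s=\bigcap_k\ker(\sigma_k-q)\subset\V^{\ot s}$ be the module of fundamental type. Its weights are the $(k_1,\dots,k_n)\in\Z_{\ge0}^n$ with sum $s$ such that $k_a\le1$ when $\e_a=1$, and they have multiplicity one. On $\V^{\ot s}\ot\V$, with the last factor labeled by $0$, we put
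\begin{equation*}
R^{(s)}(w)=R_{1,0}(w)R_{2,0}(q^2w)\cdots R_{s,0}(q^{2s-2}w).
\end{equation*}

\begin{lem}\label{lem:fusion}
Let $s\ge1$.
\begin{itemize}
\item[(1)] $R^{(s)}(w)$ preserves $\W_s\ot\V$, and its only pole on this space is a simple pole at $w=1$.
\item[(2)] $R^{(s)}(w)$ preserves $\V\ot\W_{s-1}\ot\V$, and its residue at $w=1$ maps this space into $\W_s\ot\V$.
\end{itemize}
\end{lem}
\pf We have $R^{(s)}(w)=c\,\check R_1(w)\cdots\check R_s(q^{2s-2}w)$, where $c$ moves the first tensor factor to the last place. By \eqref{eq:YB}, $R^{(s)}(w)$ preserves the kernel of $\check R_k(q^{-2})=\sigma_k-q$ for each $k<s$. This proves the invariance of both spaces.

(1) At $w=q^{2-2k}$ with $2\le k\le s$, only the $k$-th factor is singular, and its residue is a scalar. The factor on its left is $\sigma_{k-1}-q$, which commutes with $\check R_j$ for $j>k$. So the residue vanishes on $\W_s\ot\V$.

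(2) The case $s=1$ is trivial. For $s\geq 2$, the residue is a multiple of $cB$, where $B=\check R_2(q^2)\cdots\check R_s(q^{2s-2})$. By (1) for $s-1$, $B$ maps $\V\ot\W_{s-1}\ot\V$ into $\V\ot\V\ot\W_{s-1}$. Since the leftmost factor of $B$ is $\sigma_2+q^{-1}$, the image is also killed by $\sigma_2-q$. Hence it lies in $\V\ot\W_s$.
\qed

\subsection{Transfer matrices}
Fix $\ell\ge1$, and let $\bV=\V^{\ot\ell}\ot\C[x_1^{\pm1},\dots,x_\ell^{\pm1}]$. For $\bfm=(m_1,\dots,m_n)\in\Z_{\geq0}^n$ with sum $\ell$, let $\bV_\bfm$ be the weight space in which $v_a$ occurs $m_a$ times.

A {\em twist} is an element $z=(z_1,\dots,z_n)\in(\C^\times)^n$, regarded as a diagonal operator on $\V$ and on its tensor powers. The {\em transfer matrices} are the operators on $\bV$ given by
\begin{equation*}
t_s(u)={\rm tr}_{\W_s}\left(z\,R^{(s)}_{\ell}(u/x_\ell)\cdots R^{(s)}_{1}(u/x_1)\right)\qquad(s\ge0).
\end{equation*}
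Here $z$ acts on $\W_s$, and $R^{(s)}_j$ acts on $\W_s$ and the $j$-th factor of $\V^{\ot \ell}$. They preserve each $\bV_\bfm$. By Lemma \ref{lem:fusion}, $t_s(u)\prod_j(u-x_j)$ is a polynomial in $u$. Put $T(u)=\sum_{s\ge 0}t_s(u)\la^s$.

\begin{lem}\label{lem:ends}
On $\bV_\bfm$, the series $T(\infty)$ and $T(0)$ are the scalars
\begin{equation*}
\prod_{\e_a=0}\left(1-\la z_aq_a^{\pm m_a}\right)^{-1}\prod_{\e_a=1}\left(1+\la z_aq_a^{\pm m_a}\right),
\end{equation*}
with the upper and the lower sign, respectively.
\end{lem}
\pf The operators $R(\infty)=P\sigma$ and $R(0)=P\sigma^{-1}$ are triangular with respect to the first factor. Their diagonal parts multiply $v_a\ot v_b$ by $q_a^{\pm\delta_{ab}}$. Only the diagonal parts contribute to the trace, which is therefore the character of $\W_s$ at $(z_aq_a^{\pm m_a})_a$.
\qed\vskip 2mm

We define the normalized transfer matrices on $\bV_\bfm$ by $\sum_s\td t_s(u)\la^s=T(u)/T(\infty)$. Writing $R_{ij}=R_{ij}(x_i/x_j)$ and $z^{(i)}$ for $z$ on the $i$-th factor, we also put
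\begin{equation}\label{eq:K}
K_i=R_{i,i-1}\cdots R_{i,1}\,z^{(i)}\,R_{i,\ell}\cdots R_{i,i+1}\qquad(1\le i\le\ell).
\end{equation}

\begin{prop}\label{prop:recursion}
We have $\td t_0(u)=1$ and
\begin{equation}\label{eq:recursion}
\td t_s(u)=(q-q^{-1})\sum_{i=1}^\ell\frac{x_iK_i}{u-x_i}\;\td t_{s-1}(q^2x_i)\qquad(s\ge1).
\end{equation}
\end{prop}
\pf The residue of $R(u/x_i)$ at $u=x_i$ is $(q-q^{-1})x_iP$. So the residue of $t_1(u)$ is $(q-q^{-1})x_iK_i$.

If we take the trace in the definition of $t_s(u)$ over $\V\ot\W_{s-1}$ instead of $\W_s$, then we get $t_1(u)t_{s-1}(q^2u)$. The difference between the two traces is the trace over $(\V\ot\W_{s-1})/\W_s$, which is regular at $u=x_i$ by Lemma \ref{lem:fusion}(2). Hence
\begin{equation*}
{\rm Res}_{u=x_i}T(u)=\la\,(q-q^{-1})\,x_iK_i\,T(q^2x_i).
\end{equation*}
This relation survives division by $T(\infty)$. Since $\td t_s(u)$ has only simple poles at the $x_i$ and vanishes at $\infty$ for $s\geq 1$, we obtain \eqref{eq:recursion}.
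\qed

\subsection{Schur--Weyl functor}
Let $\cH_\ell$ be the affine Hecke algebra. It is generated by $h_1,\dots,h_{\ell-1}$ and commuting invertible elements $x_1,\dots,x_\ell$, subject to the braid relations and
\begin{equation*}
(h_j-q)(h_j+q^{-1})=0,\qquad h_jx_{j+1}h_j=x_j,\qquad h_jx_k=x_kh_j\quad(k\ne j,j+1).
\end{equation*}
We regard $\bV$ as the left $\cH_\ell$-module induced from the action $h_j\mapsto\sigma_j$ of the finite Hecke algebra on $\V^{\ot\ell}$. If $s_j$ exchanges the variables $x_j$ and $x_{j+1}$, then
\begin{equation}\label{eq:h}
h_j=\sigma_js_j+(q-q^{-1})\frac{x_j}{x_j-x_{j+1}}(1-s_j)\quad\text{on $\bV$}.
\end{equation}
The finite Hecke algebra is semisimple, so each $\bV_\bfm$ is a projective $\cH_\ell$-module. The Schur--Weyl functor (cf.~\cite{KL}) is the exact functor
\begin{equation*}
\F_\e(L)=L\ot_{\cH_\ell}\bV
\end{equation*}
on finite-dimensional right $\cH_\ell$-modules. The transfer matrices commute with each other and with $\cH_\ell$ (this also follows from Proposition \ref{prop:central} below), so they act on each weight space $\F_\e(L)_\bfm$.

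We write $L\circ L'$ for the induction product. For $c\in\C^\times$, let $L(c)$ be obtained from $L$ by multiplying the action of each $x_j$ by $c$. We say that $L$ {\em has a central character} if the symmetric polynomials in the $x_j$ act by scalars. This holds for irreducible modules and for their products.

\section{Double affine Hecke algebra}\label{sec:DAHA}

\subsection{The center}
Let $\bH$ be generated by $\cH_\ell$ and an invertible element $\rho$, subject to
\begin{equation*}
\rho x_j=x_{j+1}\rho\quad(x_{\ell+1}=x_1),\qquad \rho h_j=h_{j+1}\rho\quad(j\le\ell-2),\qquad\rho^2h_{\ell-1}=h_1\rho^2 .
\end{equation*}
This is the double affine Hecke algebra of $GL_\ell$ with shift parameter $1$. The elements
\begin{equation*}
y_j=h_{j-1}^{-1}\cdots h_1^{-1}\rho\,h_{\ell-1}\cdots h_j\qquad(1\le j\le\ell)
\end{equation*}
commute, and together with the $h_j$ they generate a second affine Hecke algebra. Multiplication gives an isomorphism $\cH_\ell\ot\C[y^{\pm1}]\cong\bH$ of vector spaces. Let $A_x$ and $A_y$ be the rings of symmetric Laurent polynomials in the $x_j$ and in the $y_j$. Let $\cZ$ be the center of $\bH$, and $\M={\rm Spec}\,\cZ$.

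\begin{thm}[{\cite{Ob}}]\label{thm:Ob}
The center $\cZ$ contains $A_x$ and $A_y$, and $\M$ is a smooth irreducible variety of dimension $2\ell$. There is a projective $\cZ$-module $E$ of rank $\ell!$ such that $\bH\cong{\rm End}_\cZ(E)$.
\end{thm}

In particular, $\cZ$ is a direct summand of $\bH$, so it is finite and projective over $A_x\ot A_y$. Every fiber of $\M\to{\rm Spec}\,A_x$ has pure dimension $\ell$ and is finite over ${\rm Spec}\,A_y$.

Let $\bH^{\rm reg}$ be obtained by inverting $\prod_{i\ne j}(x_i-x_j)(x_i-q^2x_j)$. Consider the usual intertwiners, and their products
\begin{equation}\label{eq:Phi}
\Phi_j=h_j-(q-q^{-1})\frac{x_j}{x_j-x_{j+1}},\qquad K_i=\Phi_{i-1}\cdots\Phi_1\,\rho\,\Phi_{\ell-1}\cdots\Phi_i .
\end{equation}
Put $f(w)=(qw-q^{-1})/(w-1)$. The elements $\Phi_jf(x_j/x_{j+1})^{-1}$ and $\rho$ generate the extended affine Weyl group $\mf S_\ell\ltimes\Z^\ell$, and $\bH^{\rm reg}$ is the crossed product of this group with the localized ring $\C[x^{\pm1}]^{\rm reg}$. The element $K_i$ is $\prod_{j\ne i}f(x_i/x_j)$ times the $i$-th translation, and the translations commute with the $x_j$. Therefore
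\begin{equation}\label{eq:reg}
\bH^{\rm reg}=\C[x^{\pm1},K^{\pm1}]^{\rm reg}\rtimes\mf S_\ell ,
\end{equation}
where $\mf S_\ell$ permutes the pairs $(x_i,K_i)$, and acts freely on the spectrum. The center is the ring of invariants. Thus the fiber of $\M$ over a regular point $x$ is the torus with coordinates $K_1,\dots,K_\ell$.

By \eqref{eq:h}, and since $\sigma$ commutes with $z\ot z$, the action of $\cH_\ell$ on $\bV_\bfm$ extends to $\bH$ by
\begin{equation*}
\rho\big(v_{a_1}\ot\cdots\ot v_{a_\ell}\,\psi(x_1,\dots,x_\ell)\big)=z_{a_\ell}\,v_{a_\ell}\ot v_{a_1}\ot\cdots\ot v_{a_{\ell-1}}\,\psi(x_2,\dots,x_\ell,x_1).
\end{equation*}
Here $\Phi_j$ acts as $s_j\check R_j(x_j/x_{j+1})$. Hence the element $K_i$ in \eqref{eq:Phi} acts as the operator \eqref{eq:K}.

Suppose that $\bfm\in\{0,1\}^n$, and let $v=v_{a_1}\ot\cdots\ot v_{a_\ell}\in\bV_\bfm$ with $a_1<\dots<a_\ell$. Then $v$ freely generates $\bV_\bfm$ over $\cH_\ell$. We have $y_jv=z_{a_j}v$, since each $h_k^{\pm1}$ in $y_j$ acts as a flip in this computation. So in this case
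\begin{equation}\label{eq:regular weight}
\bV_\bfm\cong\bH\ot_{\C[y^{\pm1}]}\C_z ,
\end{equation}
where $y_j$ acts on $\C_z$ by $z_{a_j}$.

\begin{prop}\label{prop:central}
Define $\theta_s(u)\in\bH^{\rm reg}(u)$ by $\theta_0=1$ and the recursion \eqref{eq:recursion}.
\begin{itemize}
\item[(1)] $\theta_s(u)\prod_j(u-x_j)$ belongs to $\cZ[u]$.
\item[(2)] For all $\e$, $\bfm$ and $z$, $\theta_s(u)$ acts on $\bV_\bfm$ as $\td t_s(u)$.
\item[(3)] $\sum_s\theta_s(0)\la^s=\prod_j(1-\la qy_j)(1-\la q^{-1}y_j)^{-1}$.
\end{itemize}
\end{prop}
\pf By induction on $s$, $\theta_s(u)$ is symmetric in the pairs $(x_i,K_i)$, so it is central in $\bH^{\rm reg}$. By Proposition \ref{prop:recursion}, it acts as $\td t_s(u)$ on the localization of $\bV_\bfm$.

Now take $n=\ell$ and $\bfm=(1,\dots,1)$, and regard the $z_a$ as indeterminates. By \eqref{eq:regular weight}, the map $h\mapsto hv$ is an isomorphism from $\bH$ onto $\bV_\bfm[z^{\pm1}]$. The coefficients of $\td t_s(u)\prod_j(u-x_j)$ preserve $\bV_\bfm[z^{\pm1}]$. Applying them to $v$ gives (1), and then (2) follows. Applying Lemma \ref{lem:ends} to $v$ gives (3).
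\qed

\subsection{Spectral sheaves}
For a finite-dimensional right $\cH_\ell$-module $L$, and for given $\e$, $\bfm$, $z$, we define coherent sheaves on $\M$ by
\begin{equation*}
\ms S_L=L\ot_{\cH_\ell}E,\qquad \ms G={\rm Hom}_\bH(E,\bV_\bfm).
\end{equation*}
The first does not depend on $\e$, $\bfm$, $z$, and the second does not depend on $L$. Note that $\bV_\bfm\cong E\ot_\cZ\ms G$.

\begin{prop}\label{prop:sheaves}\mbox{}
\begin{itemize}
\item[(1)] The functor $L\mapsto\ms S_L$ is exact, and $\ms S_L$ is a projective $A_y$-module of rank $\dim L$.
\item[(2)] $\ms G$ is a finite projective $A_x$-module.
\item[(3)] We have $\F_\e(L)_\bfm\cong\ms S_L\ot_\cZ\ms G$ as $\cZ$-modules, and ${\rm Tor}_k^\cZ(\ms S_L,\ms G)=0$ for $k>0$.
\end{itemize}
\end{prop}
\pf The module $E$ is projective over $\bH$, and hence over $\cH_\ell$. This gives the exactness. Moreover,
\begin{equation}\label{eq:SE}
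\ms S_L\ot_\cZ E^*\cong L\ot_{\cH_\ell}\bH\cong L\ot\C[y^{\pm1}]
\end{equation}
is free of rank $\ell!\dim L$ over $A_y$. Since $E^*$ is a projective generator of rank $\ell!$ over $\cZ$, we get (1). In the same way, (2) holds because $\bV_\bfm$ is finite and free over $A_x$. Finally,
\begin{equation*}
\ms S_L\ot^{\bf L}_\cZ\ms G\cong L\ot^{\bf L}_{\cH_\ell}(E\ot^{\bf L}_\cZ\ms G)\cong L\ot^{\bf L}_{\cH_\ell}\bV_\bfm .
\end{equation*}
This proves (3), since $\bV_\bfm$ is projective over $\cH_\ell$.
\qed\vskip 2mm

Suppose that $L$ has a central character. Then $\ms S_L$ is supported on the corresponding fiber of $\M\to{\rm Spec}\,A_x$. We denote by $\cyc(L)$ its cycle, that is, the sum of the irreducible components of this fiber weighted by the generic lengths of $\ms S_L$. It is effective, additive on exact sequences, and non-zero if $L\ne0$.

\section{Mirkovi\'c--Vilonen cycles}\label{sec:MV}

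\subsection{Two bases of $\C[\sN]$}
Fix $r\ge2$, and put $I=\{1,\dots,r-1\}$. Let $\sN\subset GL_r$ be the group of upper unitriangular matrices, and $\gamma_i(t)=1+tE_{i,i+1}$. For $\varphi\in\C[\sN]$, there are numbers $\varphi_\bfi$, indexed by the words $\bfi$ in $I$, such that
\begin{equation}\label{eq:words}
\varphi\big(\gamma_{i_1}(t_1)\cdots\gamma_{i_k}(t_k)\big)=\sum_{a_1,\dots,a_k\ge0}\varphi_{i_1^{a_1}\cdots i_k^{a_k}}\,\frac{t_1^{a_1}\cdots t_k^{a_k}}{a_1!\cdots a_k!}
\end{equation}
for all $i_1,\dots,i_k$. We call $\bfi$ a {\em word of} $\varphi$ if $\varphi_\bfi\ne0$, and put $|\varphi|=\sum_\bfi\varphi_\bfi$. The ring $\C[\sN]$ is graded by the weight $\bfd=(d_i)_{i\in I}$, which counts the letters of a word. Let $e_i$ be the derivation given by $(e_i\varphi)_\bfi=\varphi_{i\bfi}$. For $\varphi\ne0$, let $\varepsilon_i(\varphi)$ be the largest $k$ with $e_i^k\varphi\ne0$, and put
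\begin{equation*}
e_i^{\max}\varphi=e_i^{k}\varphi/k!\qquad(k=\varepsilon_i(\varphi)).
\end{equation*}

Let $\ms C$ be the category of finite-dimensional right modules over the $\cH_\ell$ $(\ell\ge0)$ on which all eigenvalues of the $x_j$ belong to $\{\,q^{2i}\,|\,i\in I\,\}$. For $a\le b$ in $I$, let $[a,b]$ be the one-dimensional {\em segment module} on which $h_j=-q^{-1}$ and $(x_1,x_2,\dots)=(q^{2a},q^{2a+2},\dots,q^{2b})$. We write $[a]=[a,a]$. The following facts are standard \cite{Ar,LNT,Kl}.
\begin{itemize}
\item[(H1)] There is a ring isomorphism $L\mapsto[L]$ from the complexified Grothendieck ring of $\ms C$ onto $\C[\sN]$, where $[L]_\bfi$ is the dimension of the generalized $(q^{2i_1},\dots,q^{2i_\ell})$-weight space of $L$. The irreducible modules give the dual canonical basis, and the products of segment modules span $\C[\sN]$.
\item[(H2)] If $L$ is irreducible, then $e_i^{\max}[L]$ is the class of an irreducible module. Together with $\varepsilon_i([L])$, it determines $L$.
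\end{itemize}

Let $\bfd\in\Z_{\ge0}^I$ and $\ell=\sum_id_i$. A {\em configuration} is a family of monic polynomials $P_i(u)$ of degree $d_i$ $(i\in I)$. The zeros of $P_i$ are its points of color $i$. The {\em zastava space} $\sQ^\bfd$ is the reduced variety of pairs $((P_i),g)$, where $g\in\sN(\C(u))$, $g(\infty)=1$, and $P_iD$ is a polynomial for every $i\times i$ minor $D$ in the first $i$ rows of $g$. The coefficients of the polynomials $P_iD$ are its coordinates. It is irreducible and normal of dimension $2\ell$ \cite{BF}.

The fiber of $\sQ^\bfd$ over the configuration $P_i=u^{d_i}$ is the {\em central fiber}. It has pure dimension $\ell$, and we call its irreducible components the {\em MV cycles} of weight $\bfd$. Their closures in the affine Grassmannian are the stable MV cycles of \cite{BKK}.

We use the factorization property \cite{BFGM}. If a configuration is supported at distinct points $c_1,\dots,c_k$, then the classes of $g$ in $\sN((u-c_j))/\sN[[u-c_j]]$ identify the fiber with a product of $k$ central fibers. The same holds in families, for groups of points which remain disjoint. For example, the fiber over $\ell$ distinct points is $\C^\ell$, and the coordinate at a point of color $i$ is the residue of $g_{i,i+1}$.

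\begin{thm}[{\cite[Sections 4--7]{BKK}; see also \cite{BG,Ka}}]\label{thm:BKK}
The ring $\C[\sN]$ has a basis $\{b_Z\}$ indexed by the MV cycles, compatible with weights, with the following properties.
\begin{itemize}
\item[(1)] All $(b_Z)_\bfi$ are non-negative. The basis contains $1$ and is stable under each $e_i^{\max}$.
\item[(2)] $\varepsilon_i(b_Z)$ is the order of the pole of $g_{i,i+1}$ at a generic point of $Z$.
\item[(3)] Place $Z_1$ at $0$ and $Z_2$ at $c\neq0$. If the limit of the cycle $Z_1\times Z_2$ as $c\to0$ is $\sum_Zn_ZZ$, then $b_{Z_1}b_{Z_2}=\sum_Zn_Zb_Z$.
\end{itemize}
\end{thm}

Part (3) is \cite[Theorem 7.11]{BKK}, and part (2) fixes the direction in which words are read. The other convention differs by the reversal of words. This is an automorphism of $\C[\sN]$ preserving the dual canonical basis, so the choice does not affect our results on bases.

For $L\in\ms C$, we define $a_Z(L)$ by \eqref{eq:a}, and put $C(L)=\sum_Za_Z(L)Z$.

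\begin{lem}\label{lem:segment}\mbox{}
\begin{itemize}
\item[(1)] If $L$ is irreducible and $b_Z$ is a multiple of $[L]$, then $b_Z=[L]$.
\item[(2)] Let $\Delta=[a,b]$. There is exactly one MV cycle $Z_\Delta$ of the weight of $\Delta$ on which $g_{i,i+1}=0$ for all $i\ne a$. We have $b_{Z_\Delta}=[\Delta]$.
\end{itemize}
\end{lem}
\pf (1) Apply the operators $e_i^{\max}$ until the weight is zero. By (H2) and Theorem \ref{thm:BKK}(1), both elements become $1$.

(2) The matrices $1+u^{-1}\sum_{j=a+1}^{b+1}c_jE_{aj}$ form a subvariety of dimension $b-a+1$ in the central fiber, so such a cycle exists. Let $Z$ be any such cycle. By Theorem \ref{thm:BKK}(2), all words of $b_Z$ begin with $a$. The coefficient of a word is unchanged when neighboring letters $i,j$ with $|i-j|>1$ are exchanged. If $i+1$ preceded $i$ in a word of $b_Z$, then such exchanges would bring a letter greater than $i$ to the front. So $(a,a+1,\dots,b)$ is the only word of $b_Z$, and $b_Z=[\Delta]$ by (1).
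\qed

\subsection{Embedding into the zastava space}
Let $U$ be the open set of configurations whose points are non-zero and have no ratio $q^{2j}$ with $0<|j|\le r$. We call a configuration in $U$ {\em separated} if there is no such ratio for any $j\ne0$. Sending a point $c$ of color $i$ to $q^{2i}c$ defines an \'etale map $U\to{\rm Spec}\,A_x$. Let $\M_U$ be the base change of $\M$. It is smooth. It is also irreducible, since it is flat over $U$ and the general fiber is a torus.

For $p\in\M_U$, consider the infinite unitriangular matrix
\begin{equation*}
G(u)=\big(\theta_{j-i}(q^{2i}u)(p)\big)_{i\le j}\qquad(i,j\in\Z),
\end{equation*}
and let $g$ be its block with $1\le i,j\le r$. Put $P=\prod_iP_i$. There is a unique factorization
\begin{equation}\label{eq:polar}
g=g_-g_+,\qquad g_-\in\sN(\C[u,P^{-1}]),\quad g_-(\infty)=1,
\end{equation}
with $g_+\in\sN(\C(u))$ regular at the zeros of $P$. We call $g_-$ the {\em polar factor} of $g$.

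\begin{prop}\label{prop:embedding}
The polar factor defines a morphism $\phi:\M_U\to\sQ^\bfd$ over the space of configurations. It is an open immersion on an open set $\M'$ which contains the fibers over all separated configurations.
\end{prop}
\pf {\em Step 1}. The entries of $g_\pm$ are computed by partial fractions, by induction on $j-i$. By Proposition \ref{prop:central}(1), the $i$-th row of $g$ has denominator $\prod_{i'}P_{i'}(q^{2(i-i')}u)$. On $U$, the factors with $i'\ne i$ are prime to $P$. Hence $g_-$ depends regularly on $p$.

Suppose that the configuration is separated and consists of distinct points, and let $c$ be a point of color $i$. Only the $i$-th row of $g$ has a pole at $c$, and the pole is simple. Let $K$ be the coordinate in \eqref{eq:reg} paired with $x=q^{2i}c$, and put $\kappa=(q-q^{-1})cK$. By \eqref{eq:recursion},
\begin{equation*}
{\rm Res}_{u=c}\,g_{ij}(u)=\kappa\,g_{i+1,j}(c)\qquad(j>i).
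\end{equation*}
Therefore $g\in\gamma_i\big(\kappa/(u-c)\big)\,\sN[[u-c]]$. So $g_-$ satisfies the conditions defining $\sQ^\bfd$, and on this fiber $\phi$ is, up to rescaling, the inclusion $(\C^\times)^\ell\subset\C^\ell$. Such points $p$ are dense in $\M_U$. It follows that $\phi$ is a birational morphism to $\sQ^\bfd$.

{\em Step 2}. Step 1 applies to any larger diagonal block of $G$, after shrinking $U$ to an open set which still contains all separated configurations. On a dense set, and hence everywhere, the polar factor of the larger block is $g_-$ extended by the identity matrix.

Now let $p,p'$ lie over a separated configuration, with matrices $G,G'$, and suppose that $\phi(p)=\phi(p')$. Then $H=G^{-1}G'$ is regular at the zeros of $P$. All poles of its entries are obtained from these zeros by multiplying by powers of $q^2$, and
\begin{equation*}
H_{ij}(q^2u)=H_{i+1,j+1}(u).
\end{equation*}
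So $H$ has no poles. Since $H(\infty)=1$, we get $G=G'$. By Proposition \ref{prop:central}(3), $G(0)$ determines the power sums of the $y_j$, because $q$ is not a root of unity. Thus $p$ and $p'$ have the same image in ${\rm Spec}\,A_y$, and the fiber of $\phi$ through $p$ is finite.

{\em Step 3}. Let $\M'$ be the open set where $\phi$ is quasi-finite. By Step 2, it contains the required fibers. Since $\phi$ is birational and $\sQ^\bfd$ is normal, Zariski's main theorem shows that $\phi|_{\M'}$ is an open immersion.
\qed\vskip 2mm

From now on we identify $\M'$ with its image. For a cycle $C$ on a fiber of $\sQ^\bfd$, we write $C^\circ$ for its restriction to $\M'$. At this point we do not know that $Z^\circ\neq0$ for every MV cycle $Z$.

\subsection{The cycle of a module}
Let $L_1,\dots,L_k\in\ms C$ have central characters. For $c_1,\dots,c_k\in\C^\times$ with $c_i/c_j\notin q^{2\Z}$ $(i\ne j)$, the central character of $L_1(c_1)\circ\cdots\circ L_k(c_k)$ comes from the separated configuration in which the weight of $L_j$ is placed at $c_j$. We say that the sequence $(L_1,\dots,L_k)$ is {\em good} if
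\begin{equation}\label{eq:good}
\cyc\big(L_1(c_1)\circ\cdots\circ L_k(c_k)\big)=\big(C(L_1)\times\cdots\times C(L_k)\big)^\circ
\end{equation}
for all such $c_1,\dots,c_k$.

\begin{lem}\label{lem:collision}
A good sequence remains good when $L_j,L_{j+1}$ are replaced by $L_j\circ L_{j+1}$.
\end{lem}
\pf Fix the $c_i$ for $i\ne j+1$, and let $c=c_{j+1}$ vary in a Zariski neighborhood $B$ of $c_j$ on which the configuration stays in $U$ and $c$ avoids the other $c_i$. The induced modules form a free $\mc O_B$-module. Since $E$ is projective over $\cH_\ell$, their spectral sheaves form a coherent sheaf on $\M_U\times_UB$ which is flat over $B$.

By \eqref{eq:good}, which holds for all but countably many $c$, the cycle of this sheaf on $\M'\times_UB$ is the restriction of the closure of the family $C(L_1)\times\cdots\times C(L_k)$. By flatness, the cycle of the fiber at $c=c_j$ is its intersection with the divisor $c=c_j$ \cite[Lemma A.2.7]{Fu}. By Theorem \ref{thm:BKK}(3) and factorization, this intersection is obtained by replacing $C(L_j)\times C(L_{j+1})$ with $C(L_j\circ L_{j+1})$.
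\qed

\begin{lem}\label{lem:good}
Every sequence $(L_1,\dots,L_k)$ is good.
\end{lem}
\pf {\em Step 1}. Suppose that $L_j=[i_j]$ for all $j$, and let $L$ be the induced module in \eqref{eq:good}. Its central character is regular. By \eqref{eq:reg}, $L\ot_{\cH_\ell}\bH$ is free of rank $\ell!$ over the coordinate ring $\C[K^{\pm1}]$ of the fiber. By \eqref{eq:SE}, $\cyc(L)$ is the whole fiber with multiplicity one. So the sequence is good. By Lemma \ref{lem:collision}, the same holds whenever each $L_j$ is a product of modules $[i]$.

{\em Step 2}. Suppose that each $L_j=\Delta_j$ is a segment module, and let $v$ be the canonical generator of the induced module $L$. The eigenvalues $w_1,\dots,w_\ell$ of $x_1,\dots,x_\ell$ on $v$ are distinct, so the elements \eqref{eq:Phi} act on $L\ot_{\cH_\ell}\bH$. We have
\begin{equation*}
(v\ot1)\,\theta_1(u)=(q-q^{-1})\sum_i\frac{w_i}{u-w_i}\,(v\ot1)K_i .
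\end{equation*}
If the positions $i-1$ and $i$ belong to the same segment, then $v\Phi_{i-1}=0$ by \eqref{eq:Phi}, and hence $(v\ot1)K_i=0$. So the residue of $\theta_1(u)$ at $w_i$ kills $v\ot1$. Being central, it kills $L\ot_{\cH_\ell}\bH$, and it vanishes on the support of $\ms S_L$. By Lemma \ref{lem:segment}(2), we conclude that
\begin{equation*}
\cyc(L)=\nu\,(Z_{\Delta_1}\times\cdots\times Z_{\Delta_k})^\circ\neq 0
\end{equation*}
for an integer $\nu\ge1$.

For $\Delta=[a,b]$, put $J_\Delta=[a]\circ\cdots\circ[b]$. The word $(a,\dots,b)$ has coefficient one in $[J_\Delta]$. So $Z_\Delta$ has coefficient at most one in $C(J_\Delta)$, by Theorem \ref{thm:BKK}(1) and (3). Since $L$ is a quotient of $J_{\Delta_1}(c_1)\circ\cdots\circ J_{\Delta_k}(c_k)$, Step 1 gives $\nu\le1$. Hence the sequence is good.

{\em Step 3}. By Lemma \ref{lem:collision}, \eqref{eq:good} holds when each $L_j$ is a product of segment modules. Both sides are additive in each $L_j$, so the lemma follows from (H1).
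\qed\vskip 2mm

Let $\M_\bfd$ be the fiber of $\M$ over the central character in which $q^{2i}$ occurs $d_i$ times. It corresponds to the configuration with all points at $u=1$, so it is an open subset of the central fiber.

\begin{thm}\label{thm:cycle}
The map $Z\mapsto Z^\circ$ is a bijection from the MV cycles of weight $\bfd$ to the irreducible components of $\M_\bfd$, and $Z^\circ$ has degree $|b_Z|$ over ${\rm Spec}\,A_y$. If $L\in\ms C$ is irreducible of weight $\bfd$, then
\begin{equation*}
\cyc(L)=\sum_Za_Z(L)\,Z^\circ .
\end{equation*}
In particular, every $a_Z(L)$ is a non-negative integer.
\end{thm}
\pf The formula is Lemma \ref{lem:good} with $k=1$. Let $\delta(Z)$ be the degree of $Z^\circ$ over ${\rm Spec}\,A_y$, with $\delta(Z)=0$ if $Z^\circ=0$. By Proposition \ref{prop:sheaves}(1),
\begin{equation*}
\sum_Za_Z(L)\,\delta(Z)=\dim L=\sum_Za_Z(L)\,|b_Z|
\end{equation*}
for all irreducible $L$ of weight $\bfd$. The matrix $(a_Z(L))$ is invertible, so $\delta(Z)=|b_Z|$. This number is positive by Theorem \ref{thm:BKK}(1). Hence every $Z$ meets $\M_\bfd$, and $a_Z(L)$ is the generic length of $\ms S_L$ along $Z^\circ$.
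\qed

\subsection{Spectral decomposition}
Let $\V_\bfd$ be the tensor product of $\ell$ natural representations whose spectral parameters are the $q^{2i}$, each taken $d_i$ times. It is the image under $\F_\e$ of a product of modules $[i]$, and this product has every irreducible $L$ of weight $\bfd$ as a composition factor.

Let $\Sigma=\Sigma(\e,\bfm,z)$ be the set of joint eigenvalues $\tau=(\tau_s(u))_{s\ge0}$ of the transfer matrices on the weight space $(\V_\bfd)_\bfm$. It contains all eigenvalues on $\F_\e(L)_\bfm$. We write $\F_\e(L)_{\bfm,\tau}$ for the generalized eigenspace. Let $p(\tau)$ be the polar factor at $u=1$ of the matrix
\begin{equation*}
\big(\tau_{j-i}(q^{2i}u)\big)_{1\le i\le j\le r}.
\end{equation*}
Passing from $t_s$ to $\td t_s$ multiplies this matrix on the right by a constant element of $\sN$, and does not change $p(\tau)$.

\begin{thm}\label{thm:spectrum}
Let $\e$, $\bfm$ and $z$ be arbitrary.
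\begin{itemize}
\item[(1)] The map $\tau\mapsto p(\tau)$ is an injection of $\Sigma$ into $\M_\bfd$.
\item[(2)] Let $\mu(\tau,Z)$ be the intersection multiplicity of $Z^\circ$ and the cycle of $\ms G$ at $p(\tau)$ in $\M$. It is positive if $p(\tau)\in Z$, and zero otherwise. For every irreducible $L\in\ms C$ of weight $\bfd$, we have
\begin{equation}\label{eq:main}
\dim\F_\e(L)_{\bfm,\tau}=\sum_Za_Z(L)\,\mu(\tau,Z).
\end{equation}
Thus $\tau$ occurs in $\F_\e(L)$ if and only if $p(\tau)$ lies on a cycle $Z$ with $a_Z(L)>0$.
\item[(3)] Suppose that $\bfm\in\{0,1\}^n$ and $z$ is generic. Then each $p(\tau)$ lies on a single MV cycle $Z$, and $\mu(\tau,Z)=1$. Each $Z$ contains exactly $|b_Z|$ of the points $p(\tau)$.
\end{itemize}
\end{thm}
\pf (1) The center $\cZ$ acts on $(\V_\bfd)_\bfm$ with finite support in $\M_\bfd$. By Proposition \ref{prop:central}(2), a point $p$ of the support gives an eigenvalue $\tau$, every eigenvalue arises in this way, and $p(\tau)=\phi(p)$. Since $\phi$ is injective on $\M_\bfd$, the support is in bijection with $\Sigma$. In particular, $\F_\e(L)_{\bfm,\tau}$ is the stalk of the $\cZ$-module $\F_\e(L)_\bfm$ at $p(\tau)$.

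(2) Put $p=p(\tau)$. By Proposition \ref{prop:sheaves}, the support of $\ms G$ contains $p$, has pure dimension $\ell$, and meets $\M_\bfd$ in a finite set. For a coherent sheaf $\ms S$ supported on $\M_\bfd$, put
\begin{equation*}
\chi(\ms S)=\sum_k(-1)^k\dim{\rm Tor}^\cZ_k(\ms S,\ms G)_p .
\end{equation*}
The local ring of $\M$ at $p$ is regular of dimension $2\ell$ and contains a field. By Serre's theorem \cite[Chapter V]{Se}, $\chi$ vanishes on sheaves with support of dimension less than $\ell$, and $\chi(\mc O_{Z^\circ})=\mu(\tau,Z)$ is positive if $p\in Z^\circ$. By Theorem \ref{thm:cycle}, $\chi(\ms S_L)$ is therefore the right-hand side of \eqref{eq:main}. By Proposition \ref{prop:sheaves}(3), it is the left-hand side.

(3) For generic $z$, the $\ell!$ modules \eqref{eq:regular weight} obtained by permuting $z_{a_1},\dots,z_{a_\ell}$ are isomorphic, since they are induced from isomorphic irreducible principal series of the second affine Hecke algebra. Their direct sum is $\bH\ot_{A_y}\C_z$. By \eqref{eq:SE}, $\F_\e(L)_\bfm$ and $\ms S_L\ot_{A_y}\C_z$ have the same length at every point.

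For generic $z$, the cycle $Z^\circ$ has $|b_Z|$ points over $z$. Near each of them, there is no other component, $Z^\circ$ is \'etale over ${\rm Spec}\,A_y$, and $\ms S_L$ has a filtration with $a_Z(L)$ factors isomorphic to $\mc O_{Z^\circ}$. So the length at such a point is $a_Z(L)$. This is non-zero for some $L$, and comparison with \eqref{eq:main} gives $\mu(\tau,Z)=1$.
\qed

\begin{ex}{\rm
Let $r=3$ and $\bfd=(1,1)$. The central fiber consists of the matrices $1+A/(u-1)$ with $A$ strictly upper triangular and $A_{12}A_{23}=0$. Its two components correspond to the two one-dimensional modules of weight $\bfd$. An eigenvalue on $\V(q^2)\ot\V(q^4)$ occurs in the exterior square if and only if $A_{23}=0$, that is, $\tau_1(u)$ is regular at $u=q^4$. It occurs in the symmetric square if and only if $\tau_1(u)$ is regular at $u=q^2$.
}\end{ex}

\begin{rem}{\rm
There is no loss of generality in considering $\ms C$. For large $r$, any irreducible $\cH_\ell$-module is a product $L_1(c_1)\circ\cdots\circ L_k(c_k)$ as in \eqref{eq:good}, with each $L_j$ irreducible. Its dimension is $\prod_j\dim L_j$ times a multinomial coefficient. So Lemma \ref{lem:good} and the proof of Theorem \ref{thm:cycle} show that each product $Z_1\times\cdots\times Z_k$ meets $\M'$, and has multiplicity $\prod_ja_{Z_j}(L_j)$. The proof of Theorem \ref{thm:spectrum} then applies with these products in place of the MV cycles.
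}\end{rem}

\section{Real modules}\label{sec:real}

\subsection{The invariant $\La$}
An irreducible module $S\in\ms C$ is {\em real} if $S\circ S$ is irreducible. Two irreducible modules {\em commute} if their product is irreducible; in that case the products in the two orders are isomorphic.

The category $\ms C$ is monoidally equivalent to the category of finite-dimensional nilpotent modules over the quiver Hecke algebras of type $A_{r-1}$ \cite{BK,KKK}. Let $\La(L,L')\in\Z$ be the degree of the renormalized $R$ matrix of two irreducible modules, and put $\mf d(L,L')=\La(L,L')+\La(L',L)$. We use the following results of \cite[Section 3]{KKKO1} and \cite[Sections 3.1, 3.2 and 4.1]{KKKO2}, in which $L,L',L''$ are irreducible and $S$ is real.
\begin{itemize}
\item[(R1)] We have $\mf d(L,L')\ge0$, and $\mf d(S,L)=0$ if and only if $S$ and $L$ commute. In particular, $\La(S,S)=0$. All powers $S^{\circ k}$ are real.
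\item[(R2)] If $X$ is a composition factor of $L\circ L'$, then
\begin{equation*}
\La(L'',X)\le\La(L'',L)+\La(L'',L'),\qquad\La(X,L'')\le\La(L,L'')+\La(L',L'').
\end{equation*}
Equality holds in both if $L\circ L'$ is irreducible.
\item[(R3)] The head of $S\circ L$ is irreducible, occurs once, and determines $L$ for fixed $S$. Every composition factor $X$ satisfies $\La(S,X)\le\La(S,L)$, with equality exactly for the head. The same holds for $L\circ S$, with $\La(\,\cdot\,,S)$ in place of $\La(S,\,\cdot\,)$.
\item[(R4)] If $S$ and $L$ do not commute, then $\mf d(S,X)<\mf d(S,L)$ for all composition factors $X$ of $S\circ L$.
\item[(R5)] If ${\rm End}(L\circ L)=\C$, then $L$ is real.
\end{itemize}
By \cite[Corollary 3.8]{KKOP1}, we also have:
\begin{itemize}
\item[(R6)] The number $\La([i],L)-2\varepsilon_i([L])$ depends only on $i$ and the weight of $L$.
\end{itemize}
It follows from (R2) and (R4) that all composition factors of $S^{\circ k}\circ L$ commute with $S$ when $k$ is large.

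We say that $L$ {\em occurs} in $\varphi\in\C[\sN]$ if $[L]$ has a non-zero coefficient in the expansion of $\varphi$ in the dual canonical basis. For $S$ real and $\varphi\ne0$, put
\begin{equation*}
\nu^+_S(\varphi)=\max_L\La(S,L),\qquad\nu^-_S(\varphi)=\max_L\La(L,S),
\end{equation*}
where $L$ runs over the modules occurring in $\varphi$.

\begin{lem}\label{lem:valuation}
We have $\nu_S^\pm(\varphi\psi)=\nu_S^\pm(\varphi)+\nu_S^\pm(\psi)$ for non-zero $\varphi,\psi\in\C[\sN]$.
\end{lem}
\pf We treat $\nu=\nu_S^+$; the other case is symmetric. By (R3), the heads coming from different terms of $\varphi$ do not cancel in $[S]\varphi$, and $\nu([S]\varphi)=\nu(\varphi)$. After multiplying $\varphi$ and $\psi$ by a large power of $[S]$, we may thus assume that all modules occurring in them commute with $S$.

Let $L$ and $L'$ commute with $S$, and let $X$ be a composition factor of $L\circ L'$. Adding the two inequalities in (R2) for $L''=S$ gives $\mf d(S,X)\le0$. By (R1), both are equalities and $X$ commutes with $S$. So the classes of the irreducible modules commuting with $S$ span a subalgebra of $\C[\sN]$, which is graded by $\La(S,\,\cdot\,)$. This algebra is a domain, and $\nu$ is its degree function.
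\qed

\begin{lem}\label{lem:support}
Let $L$ be irreducible, and suppose that every word of $\varphi\ne0$ is a word of $[L]$. Then $\nu^\pm_S(\varphi)\le\nu^\pm_S([L])$ for every real $S$.
\end{lem}
\pf Put $B_h=\gamma_h(t_{h,h})\gamma_{h+1}(t_{h,h+1})\cdots\gamma_{r-1}(t_{h,r-1})$, and consider the birational parametrization $B_{r-1}\cdots B_2B_1$ of $\sN$. For $j,k\ge1$ with $j+k\le r$, let $D_{k,j}$ be the minor with rows $1,\dots,k$ and columns $j+1,\dots,j+k$. In the planar network of this product, only one family of non-intersecting paths contributes to $D_{k,j}$, and
\begin{equation*}
D_{k,j}=\prod_{h=1}^k\ \prod_{l=h}^{h+j-1}t_{h,l}.
\end{equation*}
So the variables $t_{h,l}$ are Laurent monomials in the $D_{k,j}$. These minors form the standard initial cluster of $\C[\sN]$, and each monomial in them is the class of an irreducible module \cite{LNT,KKKO2}.

By \eqref{eq:words}, every monomial in the $t_{h,l}$ which appears in $\varphi$ also appears in $[L]$. Choose a monomial $D$ in the $D_{k,j}$ such that $D[L]$ is a polynomial in them. Then every module occurring in $D\varphi$ occurs in $D[L]$. Hence $\nu^\pm_S(D\varphi)\le\nu^\pm_S(D[L])$, and we apply Lemma \ref{lem:valuation}.
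\qed

\begin{lem}\label{lem:companion}
Let $S$ be real and $i\in I$. For large $k$, the head $S_i$ of $[i]\circ S^{\circ k}$ is real, commutes with $S$, and satisfies $\La(S_i,S)=\La([i],S)$.
\end{lem}
\pf For large $k$, $S_i$ commutes with $S$. By (R3), $\La(S_i,S^{\circ k})=\La([i],S^{\circ k})$, and (R2) gives the stated equality. To see that $S_i$ is real, we use an argument from \cite{KKOP2}. There are surjections
\begin{equation*}
[i]^{\circ2}\circ S^{\circ 2k}\longrightarrow[i]\circ S_i\circ S^{\circ k}\cong[i]\circ S^{\circ k}\circ S_i\longrightarrow S_i\circ S_i .
\end{equation*}
By (R3), the first module has an irreducible head which occurs once, and so does $S_i\circ S_i$. An endomorphism of $S_i\circ S_i$ which vanishes on the head is then zero. Hence ${\rm End}(S_i\circ S_i)=\C$, and (R5) applies.
\qed

\subsection{Spectrum of a real module}
We now show that the class of a real module is determined, up to a scalar, by its set of words.

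\begin{prop}\label{prop:atomic}
Let $S$ be real. If every word of $\varphi\in\C[\sN]$ is a word of $[S]$, then $\varphi$ is a multiple of $[S]$.
\end{prop}
\pf We use induction on the length $\ell$ of the words of $[S]$, the case $\ell=0$ being clear. Let $L$ occur in $\varphi$. It has the same weight as $S$, and Lemma \ref{lem:support} gives
\begin{equation}\label{eq:bounds}
\La(S',L)\le\La(S',S),\qquad\La(L,S')\le\La(S,S')
\end{equation}
for every real module $S'$. In particular, $\La(S,L)\le0$.

Choose $i$ with $\varepsilon=\varepsilon_i([S])>0$, and let $S_i$ and $k$ be as in Lemma \ref{lem:companion}. By that lemma, \eqref{eq:bounds} for $S'=S_i$, (R1) and (R2), we have
\begin{equation*}
\begin{split}
\La([i],S)&=\La(S_i,S)=-\La(S,S_i)\le-\La(L,S_i)\le\La(S_i,L)\\
&\le\La([i],L)+k\La(S,L)\le\La([i],L).
\end{split}
\end{equation*}
The reverse inequality is \eqref{eq:bounds} for $S'=[i]$. By (R6), $\varepsilon_i([L])=\varepsilon$ for every $L$ occurring in $\varphi$.

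By (H2), $e_i^{\max}[S]=[\bar S]$ for an irreducible module $\bar S$. Since $e_i$ is a derivation, $[\bar S]^2=e_i^{\max}[S\circ S]$, so $\bar S$ is real. Write $\varphi=\sum_Lc_L[L]$. Then
\begin{equation*}
\frac{1}{\varepsilon!}\,e_i^\varepsilon\varphi=\sum_Lc_L\,e_i^{\max}[L],
\end{equation*}
where the $e_i^{\max}[L]$ with $c_L\neq0$ are classes of distinct irreducible modules by (H2). Every word of this element is a word of $[\bar S]$. By induction, it is a multiple of $[\bar S]$. Hence only $L=S$ occurs in $\varphi$.
\qed

\begin{thm}\label{thm:real}
If $S\in\ms C$ is real, then $[S]=b_Z$ for an MV cycle $Z$. Equivalently, $\cyc(S)=Z^\circ$.
\end{thm}
\pf Choose $Z$ with $a_Z(S)\ne0$. By Theorems \ref{thm:cycle} and \ref{thm:BKK}(1), there is no cancellation of words in the sum \eqref{eq:a}. So every word of $b_Z$ is a word of $[S]$. By Proposition \ref{prop:atomic}, $b_Z$ is a multiple of $[S]$, and $b_Z=[S]$ by Lemma \ref{lem:segment}(1).
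\qed\vskip 2mm

Combining this with Theorem \ref{thm:spectrum}, we obtain the following.

\begin{cor}\label{cor:complete}
Let $S$ be real, with $[S]=b_Z$.
\begin{itemize}
\item[(1)] For all $\e$, $\bfm$ and $z$, the joint eigenvalues of the transfer matrices on $\F_\e(S)_\bfm$ are exactly the $\tau\in\Sigma$ with $p(\tau)\in Z$. The generalized eigenspace of $\tau$ has dimension $\mu(\tau,Z)$.
\item[(2)] If $\bfm\in\{0,1\}^n$ and $z$ is generic, then the transfer matrices are diagonalizable on $\F_\e(S)_\bfm$ with simple joint spectrum.
\end{itemize}
\end{cor}

\begin{cor}\label{cor:MV}
Let $\sN$ be a maximal unipotent subgroup of $SL_r$, for any $r\geq2$.
\begin{itemize}
\item[(1)] Every element of the dual canonical basis of $\C[\sN]$ is a non-negative integral combination of elements of the MV basis.
\item[(2)] Every real element of the dual canonical basis belongs to the MV basis. In particular, every cluster monomial does.
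\end{itemize}
\end{cor}
\pf This follows from (H1) and Theorems \ref{thm:cycle} and \ref{thm:real}, since cluster monomials are classes of real modules \cite{KKKO2}.
\qed

\begin{rem}{\rm
Theorem \ref{thm:real} does not require $[S]$ to be a cluster monomial. By a recent result of Droschl \cite{Dr}, it applies to the module attached to any rigid component of Lusztig's nilpotent variety. On the other hand, the computations in \cite[Section 2.7 and Appendix]{BKK}, which we have not used, indicate that the two bases differ for $r=6$. By Theorem \ref{thm:spectrum}(3), a sum \eqref{eq:a} with several terms means that $\F_\e(L)$ shares eigenvalues with the image of another irreducible module, for $\bfm\in\{0,1\}^n$ and generic twist.
}\end{rem}

\begin{rem}{\rm
We do not know whether Corollary \ref{cor:complete}(2) holds for all weights $\bfm$. By \eqref{eq:main}, this is equivalent to $\mu(\tau,Z)\le1$ for generic $z$, which is a question of transversality in $\M$.
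}\end{rem}

\end{document}
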